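\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}

\title[Khintchine's theorem on rectifiable sets]{Khintchine's theorem on rectifiable sets: a transition at dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
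We study the divergence case of Khintchine's theorem on $C^1$ manifolds and rectifiable sets of dimension $d<n$ in $\R^n$. It holds on all of them if and only if $d\ge3$. For surfaces we find the necessary and sufficient series that replaces Khintchine's. For curves we show that the critical power of the logarithm drops from $1$ to $1/2$. This gives the optimal rates in a theorem of R.~C.~Baker (1976).
\end{abstract}

\maketitle

\section{Introduction}

Metric Diophantine approximation on a subset of $\R^n$ asks whether its typical points can be approximated by rational points as well as typical points of $\R^n$ can. Throughout, $\psi:\N\to(0,\infty)$ is non-increasing, $\|y\|$ is the distance from $y$ to $\Z^n$ in the supremum norm, and
$$
W(\psi):=\{y\in\R^n:\ \|qy\|<\psi(q)\text{ for infinitely many }q\in\N\}.
$$
Khintchine \cite{Kh} proved that $W(\psi)$ is null or of full measure according as $\sum\psi(q)^n$ converges or diverges. A submanifold is \emph{of Khintchine type for divergence} if almost all of its points lie in $W(\psi)$ whenever this series diverges. Describing these manifolds is a long-standing problem, see \cite{BD99} and \cite[\S1]{BDV}.

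Nondegenerate manifolds have this property. This was proved for $C^3$ planar curves by Beresnevich, Dickinson and Velani \cite{BDV}, for weakly nondegenerate planar curves in \cite{BZ}, for analytic manifolds by Beresnevich \cite{Ber}, and in general by Beresnevich and Datta \cite{BDa}. See \cite{BDY} for a weighted version. Large classes of affine subspaces are treated by Ram\'irez, Simmons and S\"uess \cite{RSS} and by Huang \cite{Hu}, and it is remarked in \cite{RSS} that degeneracy appears to be irrelevant for divergence. All of these results use second order information about the manifold. For general $C^1$ manifolds, the strongest statement we know of is the following theorem of Baker \cite{Ba}.

\begin{theorem}\label{baker}
For almost every point $y$ of any $C^1$ submanifold of $\R^n$ of positive dimension,
$$\liminf_{q\to\infty}q\|qy\|^n=0.$$
\end{theorem}

We decide whether Baker's theorem can be strengthened to Khintchine's, and we find what holds when it cannot. Our starting point is the method by which Beresnevich, Datta, Ghosh and Ward \cite{BDGW} treat shrinking targets on tori. They obtain a Dirichlet type theorem with a large constant from the geometry of numbers. They then remove the constant, using the fact that the measure of a limsup set of neighbourhoods is unchanged when all radii are multiplied by a constant. This fact is \cite[Lemma~5.7]{Null} and goes back to Cassels \cite{Ca}. We need to remove an unbounded factor, and so we prove a quantitative form of this invariance on Lipschitz graphs.

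The use of Minkowski's theorem along tangent planes is taken from \cite{BLVV,Null}. Koivusalo and Ward \cite{KW} have recently combined it with porosity to bound the dimension of sets of $\ve$-badly approximable points on $C^2$ manifolds.

\subsection{$C^1$ manifolds: a special case}
We first state two consequences of the main theorem.

\begin{theorem}\label{thm1}
Let $1\le d<n$. All $d$-dimensional $C^1$ submanifolds of $\R^n$ are of Khintchine type for divergence if and only if $d\ge3$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $1\le d<n$, and for $t\ge0$ put
$$
\ell_{d,t}(q):=\begin{cases}(\log q)^{1/2+t}&\text{if }d=1,\\
\log q\,(\log\log q)^{t}&\text{if }d=2,\\
\log q\,(\log\log q)^{1+t}&\text{if }d\ge3.\end{cases}
$$
Then
$$\liminf_{q\to\infty}\;q\,\ell_{d,t}(q)\,\|qy\|^n=0$$
holds almost everywhere on every $d$-dimensional $C^1$ submanifold of $\R^n$ if and only if $t=0$.
\end{theorem}

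Section~\ref{sec:sketch} explains why dimension three is critical. The main theorem deals with all rectifiable sets and general $\psi$, and we turn to it now.

\section{Rectifiable setup and the main theorem}

Let $1\le d<n$ and $m=n-d$. We write points of $\R^n=\R^d\times\R^m$ as $y=(y',y'')$. The symbol $|\cdot|$ denotes the supremum norm of a vector, the corresponding operator norm of a derivative, or the length of an interval. Balls $B(y,r)$ are closed and taken in the supremum norm, and $\mu$ is Lebesgue measure. We write $\ll$ for an inequality up to a constant factor, and $\asymp$ if both $\ll$ and $\gg$ hold.

\begin{definition}
A subset of $\R^n$ is \emph{$d$-rectifiable} if it is covered, up to a set of Hausdorff measure $\mathcal H^d$ zero, by countably many Lipschitz images of $\R^d$.
\end{definition}

For $t>0$ define
$$
\kappa_1(t):=t^2,\qquad \kappa_2(t):=\frac{t}{\log(e+1/t)},\qquad \kappa_d(t):=t\quad(d\ge3).
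$$
These functions are increasing and satisfy
\begin{equation}\label{kappa}
\kappa_d(2t)\le4\kappa_d(t),\qquad \kappa_d(ut)\le u\,\kappa_d(t)\quad(0<u\le1).
\end{equation}
The series that governs our problem is
\begin{equation}\label{series}
\sum_{q=1}^\infty\frac{\kappa_d\big(q\psi(q)^n\big)}{q}.
\end{equation}
For $d\ge3$ this is Khintchine's series.

\begin{theorem}\label{main}
Let $1\le d<n$ and let $\psi$ be non-increasing.
\begin{itemize}
\item[(a)] If \eqref{series} diverges, then $\mathcal H^d$-almost every point of every $d$-rectifiable subset of $\R^n$ lies in $W(\psi)$.
\item[(b)] If $d\ge2$ and \eqref{series} converges, then there is a $d$-dimensional $C^1$ submanifold $\mathcal M\subset\R^n$ with $\mathcal H^d(\mathcal M\setminus W(\psi))>0$.
\item[(c)] If $d=1$ and $q\psi(q)^n\ll(\log q)^{-\alpha}$ for some $\alpha>1/2$, then there is a $C^1$ curve $\mathcal M\subset\R^n$ with $\mathcal H^1(\mathcal M\setminus W(\psi))>0$.
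\end{itemize}
\end{theorem}

\begin{remark}
Thus, for $2\le d<n$, the complement of $W(\psi)$ is purely $d$-unrectifiable if and only if \eqref{series} diverges. For curves the result is less complete. Parts (a) and (c) determine the critical power of the logarithm, including the endpoint, but we do not claim that divergence of \eqref{series} is necessary for every $\psi$. The examples in (b) and (c) are only $C^1$, and say nothing against a Khintchine theorem for smoother curves and surfaces.
\end{remark}

The next section outlines the argument. Section~\ref{sec:aux} contains two tools, one for each direction, and Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

\section{A sketch of a proof of Theorem~\ref{thm1}}\label{sec:sketch}

This section is informal and is not used later. Let $\Gamma$ be a subset of the graph of a Lipschitz map $f:\R^d\to\R^m$ that avoids the balls $B(p/q,\psi(q)/q)$. Fix $Q$, and put $\ve=Q\psi(Q)^n$ and $r=\psi(Q)/Q$. Minkowski's theorem provides a rational point close to the tangent plane at any given point of $\Gamma$. If its denominator is of size $Q$, then it lies within $r$ of the plane and within $R=\ve^{-1/d}r$ of the given point.

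There are two ways for $\Gamma$ to avoid this rational point. It may have a hole of radius $r$, which removes a proportion $(r/R)^d=\ve$ of its measure. Alternatively, the graph may bend, leaving its tangent plane by $r$ over a ball of radius $r$. The Dirichlet energy needed for this is $r^2$ times the capacity of that ball in a ball of radius $R$. Per unit volume it is
$$
\asymp (r/R)^2\quad(d=1),\qquad \asymp\frac{(r/R)^2}{\log(R/r)}\quad(d=2),\qquad \asymp(r/R)^d\quad(d\ge3),
$$
that is, $\asymp\kappa_d(\ve)$. The total measure and the total energy are finite. So if $\Gamma$ has positive measure, the sum of $\kappa_d(\ve)$ over dyadic $Q$ should converge.

For $d\ge3$ bending is no cheaper than making holes, and we recover Khintchine's series. For $d\le2$ it is cheaper, and we build graphs that bend around rational points at every scale. A small random displacement at each step ensures that they meet no more rational points than expected.

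\section{Two auxiliary results}\label{sec:aux}

\subsection{Quantitative constant invariance}
The letters $\rho$ and $\tau$ range over integer powers of $2$. For $r>0$ let $\overline r$ be the power of $2$ with $\overline r\le r<2\overline r$. Let $M$ be the Hardy--Littlewood maximal operator on $\R^d$. It is of weak type $(1,1)$ and bounded on $L^2$.

Fix a real Schwartz function $\varphi$ whose Fourier transform equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. Put $\varphi_\rho=\rho^{-d}\varphi(\cdot/\rho)$ and $f^\rho=f*\varphi_\rho$. Note that
\begin{equation}\label{repro}
\varphi_\rho*\varphi_\tau=\varphi_\tau\qquad\text{if }\tau\ge2\rho.
\end{equation}

\begin{lemma}\label{CI}
Let $f:\R^d\to\R^m$ be Lipschitz with compact support, let $F\subset\R^d$ be compact, and let $\Gamma$ be the graph of $f|_F$. There are a constant $C_0$, depending only on $f$, and functions $U_\rho\ge0$ with $\sum_\rho\|U_\rho\|_{L^1}<\infty$, with the following property. Let $x\in F$, $0<r<R\le1$, $h\ge1+\log_2(R/r)$ and $|z-x|\le R$. If the point
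$$\big(z,\ f(x)+\nabla f^{\overline R}(x)(z-x)\big)$$
is at distance at least $C_0r$ from $\Gamma$, then for some $\rho\in\{\overline r,\ \overline R,\ \overline{r/h}\}$,
\begin{equation}\label{CIbound}
MU_\rho(x)\gg\begin{cases}(r/R)^2&\text{if }d=1,\\ (r/R)^2/h&\text{if }d=2,\\ (r/R)^d&\text{if }d\ge3.\end{cases}
\end{equation}
\end{lemma}

\begin{remark}
Take $f=0$ and keep $R/r$ fixed. By the weak type inequality and the Borel--Cantelli lemma, almost every $x\in F$ is within $R$ of a hole of radius $C_0r$ at only finitely many dyadic scales. This is the constant invariance used in \cite{BDGW}, in the case of Lebesgue measure and balls. Measuring flatness by a square function is an idea of Dorronsoro \cite{Do} and Jones \cite{Jo}. The splitting by amplitude for $d=2$ is modelled on Maz'ya's capacitary inequality \cite{Ma}.
\end{remark}

\begin{proof}
Put $\Delta_\rho=f^\rho-f^{2\rho}$. Let $b_\rho$ be the convolution of $|\Delta_\rho|$ with $\rho^{-d}(1+|\cdot|/\rho)^{-d-1}$, and let $\beta_\rho=b_\rho/\rho$. Since $\Delta_\rho=\Delta_\rho*\varphi_{\rho/2}$, we have
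\begin{equation}\label{harnack}
|\nabla^i\Delta_\rho|\ll\rho^{-i}b_\rho\quad(i=0,1,2),\qquad b_\rho(u)\le2^{d+1}b_\rho(v)\quad\text{if }|u-v|\le\rho.
\end{equation}
The Fourier transform of $\Delta_\rho$ is supported on frequencies of size $\asymp1/\rho$. So Young's inequality and Plancherel's theorem give $\sum_\rho\|\beta_\rho\|_{L^2}^2\ll\|\nabla f\|_{L^2}^2$. Define
$$
V_\tau:=\sum_\rho\min\Big\{\frac\rho\tau,\frac\tau\rho\Big\}^{1/2}\beta_\rho^2,\qquad
V^*_\tau:=\sum_\rho\Big(\frac{\tau}{b_\rho}\Big)^{1/2}\mathbf 1_{\{b_\rho\ge\tau\}}\,\beta_\rho^2 .
$$
Summing geometric series gives $\sum_\tau(V_\tau+V_\tau^*)\ll\sum_\rho\beta_\rho^2$. For $\tau\le1$ let $G_\tau$ be the set of points whose distance from $F$ lies in $[\tau/4,2\tau]$, and let $G_\tau=\emptyset$ for $\tau>1$. These sets have bounded overlap and bounded union. Hence the functions $U_\tau:=\mathbf 1_{G_\tau}+V_\tau+V_\tau^*$ have summable norms.

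Suppose first that $\operatorname{dist}(z,F)\ge r$. The segment from $x$ to $z$ contains a point $u$ with $\operatorname{dist}(u,F)=r/2$, and $B(u,r/4)\subset G_{\overline r}\cap B(x,2R)$. Thus $MU_{\overline r}(x)\gg(r/R)^d$, which implies \eqref{CIbound}.

Now suppose that $\operatorname{dist}(z,F)<r$. Then $(z,f(z))$ is within $O(r)$ of $\Gamma$, so for large $C_0$,
$$
|f(z)-f(x)-\nabla f^{\overline R}(x)(z-x)|\ge C_0r/2.
$$
We have $|f-f^{\overline r}|\ll r$. By Taylor's formula for $f^{\overline R}=\sum_{\rho\ge\overline R}\Delta_\rho$ and \eqref{harnack}, the left side is
$$
\ll r+\sum_{\overline r\le\rho<\overline R}\big(b_\rho(x)+b_\rho(z)\big)+R\sum_{\rho\ge\overline R}\frac R\rho\,\beta_\rho(x).
$$
If the last term is at least $r$, the Cauchy--Schwarz inequality gives $V_{\overline R}(x)\gg(r/R)^2$. Since $V_{\overline R}$ is lower semicontinuous, $MV_{\overline R}\ge V_{\overline R}$ everywhere, and \eqref{CIbound} follows. Otherwise, if $C_0$ is large, some $u\in\{x,z\}$ satisfies
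\begin{equation}\label{bend}
\sum_{\overline r\le\rho<\overline R}b_\rho(u)\ge 9r.
\end{equation}
For these $\rho$ the ball $B(u,\rho)$ lies in $B(x,2R)$, and $\int_{B(u,\rho)}\beta_\rho^2\asymp b_\rho(u)^2\rho^{d-2}$.

If $d=1$, some $\rho$ in \eqref{bend} has $b_\rho(u)\gg r(\rho/R)^{1/4}$. Hence $\int_{B(x,2R)}V_{\overline R}\gg r^2/R$.

If $d\ge3$, some $\rho$ has $b_\rho(u)\gg r(r/\rho)^{1/4}$. Hence $\int_{B(x,2R)}V_{\overline r}\gg r^3\rho^{d-3}\gg r^d$.

If $d=2$, put $\tau=\overline{r/h}$. The sum \eqref{bend} has at most $h$ terms, so those with $b_\rho(u)\ge8\tau$ add up to at least $r$. For these terms $b_\rho\ge\tau$ on $B(u,\rho)$. Summing over them and using H\"older's inequality, we get
$$
\int_{B(x,2R)}V_\tau^*\gg\tau^{1/2}\sum b_\rho(u)^{3/2}\ge\tau^{1/2}r^{3/2}h^{-1/2}\gg r^2/h.
$$
In each case \eqref{CIbound} follows on dividing by $R^d$.
\end{proof}

\subsection{Local estimates for rational points}
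For $Q>0$ put $D(Q)=Q^{-1-1/n}$, and consider the unimodular lattice
$$
\Lambda(y,Q):=\big\{\big(Q^{1/n}(qy-p),\,q/Q\big):(p,q)\in\Z^n\times\Z\big\}.
$$
Let $\lambda_1(\Lambda)$ be the least norm of a non-zero vector of $\Lambda$. Given a symmetric convex body $\Omega\subset\R^n$, call a non-zero integer vector $(p,q)$ a \emph{$(Q,\Omega)$-approximation} to $y$ if $|q|\le Q$ and $qy-p\in Q\Omega$. A rational point of $y+\Omega$ with denominator at most $Q$ gives such an approximation, and distinct rational points give linearly independent vectors.

\begin{lemma}\label{local}
For $n\ge2$ there is $A=A(n)\in\N$ with the following property. Let $0<\delta\le1/2$ and $\lambda_1(\Lambda(y_0,P))\ge\delta$. Let $B\subset B(y_0,D(P)/\delta)$ be a ball of radius at least $\delta D(P)$. Let $Q\ge\delta^{-A}P$ and $\delta Q\le Q'\le Q$. Let $\Omega,\Omega'$ be symmetric convex bodies containing $B(0,\delta D(Q))$ and contained in $B(0,D(Q)/\delta)$. Then, with implied constants depending only on $n$:
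\begin{itemize}
\item[(i)] the proportion of $y\in B$ having a $(Q,\Omega)$-approximation is $\ll Q^{n+1}\mu(\Omega)$;
\item[(ii)] the proportion of $y\in B$ having a $(Q,\Omega)$-approximation and a $(Q',\Omega')$-approximation that are linearly independent is $\ll (QQ')^{n+1}\mu(\Omega)\mu(\Omega')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be the space of unimodular lattices in $\R^{n+1}$, with invariant probability measure $m_X$. For $(v,v_0)\in\R^n\times\R$ put $\mathsf g_t(v,v_0)=(e^{t/n}v,e^{-t}v_0)$ and $\mathsf u_z(v,v_0)=(v+v_0z,v_0)$. We use two known results.

The first is effective equidistribution of expanding horospheres, due to Kleinbock and Margulis \cite[\S\S2--3]{KM}. There are $N\in\N$ and $\gamma>0$ such that, for $w\in C_c^\infty(\R^n)$, $\Phi\in C_c^\infty(X)$, $\Lambda\in X$ and $t\ge0$,
\begin{equation}\label{KM}
\int w(z)\Phi(\mathsf g_t\mathsf u_z\Lambda)\,dz=\int w\,d\mu\int\Phi\,dm_X+O_w\big(\lambda_1(\Lambda)^{-N}\|\Phi\|_{C^N}e^{-\gamma t}\big).
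\end{equation}
Here the dependence on $\Lambda$ enters through the injectivity radius, which is $\gg\lambda_1(\Lambda)^{n+1}$.

The second consists of the mean value formulae of Siegel \cite{Si} and Rogers \cite{Ro}. The mean number of non-zero lattice vectors in a set $\cC$ is $\mu(\cC)$. As $n+1\ge3$, the mean number of linearly independent pairs in $\cC\times\cC'$ is $\mu(\cC)\mu(\cC')$.

Write $B=B(y_1,D(P_1))$, so that $\delta\le P_1/P\le1/\delta$. The lattice $\Lambda=\Lambda(y_1,P_1)$ equals $\mathsf g_s\mathsf u_z\Lambda(y_0,P)$ with $e^{|s|},|z|\le1/\delta$. Hence $\lambda_1(\Lambda)\ge\delta^4$. As $y$ runs over $B$, we have $\Lambda(y,Q)=\mathsf g_t\mathsf u_z\Lambda$, where $z=(y-y_1)/D(P_1)$ runs over $B(0,1)$ and $e^t=Q/P_1\ge\delta^{1-A}$.

The two kinds of approximation correspond to vectors of $\Lambda(y,Q)$ in
$$
\cC=Q^{1+1/n}\Omega\times[-1,1]\qquad\text{and}\qquad\cC'=Q^{1/n}Q'\Omega'\times[-Q'/Q,Q'/Q].
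$$
Both bodies contain $B(0,\delta^2)$ and lie in $B(0,1/\delta)$. So a matrix within $\delta^3$ of the identity maps them into $2\cC$ and $2\cC'$. Consider the compact set of lattices $\Lambda(y,Q)$ with $y$ as in (ii). Smoothing by convolution gives a majorant $\Phi\in C_c^\infty(X)$ of its indicator with $0\le\Phi\le1$ and $\|\Phi\|_{C^N}\ll\delta^{-O(1)}$, supported on lattices that have an independent pair in $2\cC\times2\cC'$. Then $\int\Phi\,dm_X\ll\mu(\cC)\mu(\cC')$. Apply \eqref{KM} with a fixed $w\ge\mathbf 1_{B(0,1)}$. For large $A$ the error is $\ll\delta^{4n+4}\le\mu(\cC)\mu(\cC')$. This proves (ii). The same argument with one body proves (i).
\end{proof}

The choice $y_0=0$, $P=1$, $B=B(0,2)$ is allowed for every $\delta$. We call it the \emph{global case}.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Proof of part (a)}
Up to a null set, a $d$-rectifiable set is covered by countably many $C^1$ submanifolds \cite[3.2.29]{Fe}. Each of these is locally a graph over a coordinate plane. So it suffices to treat the graph of a compactly supported Lipschitz map $f:\R^d\to\R^m$. By \eqref{kappa}, multiplying $\psi$ by a constant does not affect the divergence of \eqref{series}. It is therefore enough to show that $(x,f(x))\in W(C\psi)$ for almost every $x$, where $C\ge C_0+2$ is large and depends only on $f$.

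If $q\psi(q)^n\ge1$ infinitely often, then $W(C\psi)=\R^n$ by Dirichlet's theorem. So assume that $q\psi(q)^n<1$ for large $q$.

\smallskip
\emph{Choice of scales.} For $k\ge k_1$, with $k_1$ large, put
$$
Q_k=\max\{q:\psi(q)\ge2^{-k}\},\qquad \ve_k=Q_k2^{-nk}\le1,
$$
$$
\eta_k=2^{-k}\ve_k^{-1/d},\qquad h_k=1+\log_2(1/\ve_k).
$$
For $Q_{k-1}<q\le Q_k$, \eqref{kappa} gives $\kappa_d(q\psi(q)^n)\ll(q/Q_k)\kappa_d(\ve_k)$. Hence $\sum_k\kappa_d(\ve_k)=\infty$.

Let $\cK$ be the set of $k$ such that $\ve_i\le2^{|i-k|/2}\ve_k$ for all $i\ge k_1$. Given any $k$, let $k^*$ be an index $i$ that maximises $2^{-|i-k|/2}\ve_i$. Then $k^*\in\cK$ and $\kappa_d(\ve_k)\le2^{-|k-k^*|/2}\kappa_d(\ve_{k^*})$. Therefore
\begin{equation}\label{divK}
\sum_{k\in\cK}\kappa_d(\ve_k)=\infty.
\end{equation}
Let $(\gamma_k)$ be any of the three sequences $(2^{-k})$, $(\eta_k)$, $(2^{-k}/h_k)$. The definition of $\cK$ gives
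\begin{equation}\label{lac}
\gamma_{k'}\le2^{-(k'-k)/2}\gamma_k\qquad(k,k'\in\cK,\ k'\ge k+2).
\end{equation}
For $0\le s<k-k_1$ let $\cI(k,s)$ be the set of powers of $2$ that lie in one of the three intervals
$$\big[\gamma_k/(2Q_k),\ 2^s\gamma_k/Q_{k-s-1}\big].$$
By \eqref{lac}, for a given $s$ and a given sequence, the intervals belonging to $k,k'\in\cK$ are disjoint if $k'\ge k+2s+3$. Hence, for all $\rho$ and $s$,
\begin{equation}\label{overlap}
\#\{k\in\cK:\rho\in\cI(k,s)\}\ll s+1.
\end{equation}

\smallskip
\emph{Minkowski's theorem.} Suppose that the claim fails. Then there are $q_0>Q_{k_1}$ and a compact set $F\subset\R^d\setminus\Q^d$ of positive measure such that the graph $\Gamma$ of $f|_F$ satisfies
\begin{equation}\label{avoid}
\|qy\|\ge C\psi(q)\qquad(y\in\Gamma,\ q\ge q_0).
\end{equation}
Let $k\in\cK$ be large and $x\in F$. Put $R_0=\overline{\eta_k/Q_k}$ and $\xi=\nabla f^{R_0}(x)$, so that $|\xi|\ll1$. Since $Q_k\eta_k^d2^{-mk}=1$, Minkowski's theorem gives a non-zero integer vector $(p',p'',q)$ with
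$$
0\le q\le Q_k,\qquad|qx-p'|\le\eta_k,\qquad|qf(x)-p''-\xi(qx-p')|\le2^{-k}.
$$
By \eqref{lac}, $\eta_k\to0$ along $\cK$. Since $F$ is compact and has no rational points, $q\ge q_0$ once $k$ is large, uniformly in $x$. Define $s\ge0$ by $Q_{k-s-1}<q\le Q_{k-s}$, and put
$$
a=(p',p'')/q,\qquad r=2^{s-k}/q,\qquad R=\eta_k/q.
$$
Then $r\le\psi(q)/q$, so $\operatorname{dist}(a,\Gamma)\ge Cr$ by \eqref{avoid}. Also
$$
r/R=2^s\ve_k^{1/d},\qquad|a'-x|\le R,\qquad|f(x)+\xi(a'-x)-a''|\le r.
$$
We must have $r<R$, since otherwise $|(x,f(x))-a|\le(1+|\xi|)r<Cr$.

\smallskip
\emph{Conclusion.} If $|\nabla f^{\overline R}(x)-\xi|\le r/R$, then Lemma~\ref{CI} applies with $z=a'$ and $h=h_k$. It gives
\begin{equation}\label{alt1}
MU_\rho(x)\gg2^s\kappa_d(\ve_k)\qquad\text{for some }\rho\in\cI(k,s).
\end{equation}
Otherwise $2R_0\le\overline R\le R_1:=\overline{\eta_k/Q_{k-s-1}}$. Put $H_{k,s}=\nabla f^{R_0}-\nabla f^{2R_1}$. By \eqref{repro},
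$$\nabla f^{R_0}-\nabla f^{\overline R}=H_{k,s}-H_{k,s}*\varphi_{\overline R},$$
and so
\begin{equation}\label{alt2}
\big(M|H_{k,s}|(x)\big)^2\gg(r/R)^2\ge2^s\kappa_d(\ve_k).
\end{equation}
In the notation of the proof of Lemma~\ref{CI}, Plancherel's theorem and \eqref{harnack} give
$$
\|H_{k,s}\|_{L^2}^2\ll\sum_{R_0\le\rho\le R_1}\|\beta_\rho\|_{L^2}^2\le\sum_{\rho\in\cI(k,s)}\|U_\rho\|_{L^1}.
$$
Every $x\in F$ satisfies \eqref{alt1} or \eqref{alt2} for some $s$. The maximal inequalities therefore yield
$$
\kappa_d(\ve_k)\,\mu(F)\ll\sum_s2^{-s}\sum_{\rho\in\cI(k,s)}\|U_\rho\|_{L^1}.
$$
By \eqref{overlap}, the right side has a finite sum over $k\in\cK$. This contradicts \eqref{divK}.\qed

\subsection{Random graphs}\label{scheme}
For $d\ge3$, part (b) is immediate. Indeed, $W(\psi)$ is null, so by Fubini's theorem it meets almost every translate of a coordinate $d$-plane in a null set. For $d\le2$ we use the following scheme.

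We will choose sequences $Q_k\to\infty$ and $\ve_k\to0$, and put
$$r_k:=\ve_k^{1/n}D(Q_k).$$
The construction starts at a large index $k_0$. Implied constants do not depend on $k$ or $k_0$, and we will have $r_{k+1}\le r_k/100$ for $k\ge k_0$. Let $f_{k_0}$ be a constant map whose value is uniformly distributed in $[0,1]^m$. For $k>k_0$ we set $f_k=f_{k-1}+g_k$, where $g_k$ is a random map with $|g_k|\le21r_k$. Then $f_k$ converges uniformly to a map $f$, and $|f-f_k|\le r_k/4$. Put
$$y_k(x)=(x,f_k(x)),\qquad y(x)=(x,f(x)).$$
Let $\cF_k$ be generated by the random choices up to step $k$. In all probabilities below, $x$ is uniform in $[0,1]^d$ and independent of these choices.

It suffices to prove that
\begin{equation}\label{goal}
f\in W^{1,2}\big((0,1)^d\big)\text{ almost surely,}\qquad\PP\big(y(x)\notin W(\psi)\big)>0.
\end{equation}
Indeed, some realisation of $f$ is then a Sobolev map with $y(x)\notin W(\psi)$ on a set of positive measure. A Sobolev map agrees with a $C^1$ map outside a set of arbitrarily small measure \cite[\S6.6]{EG}, and we take $\mathcal M$ to be the graph of such a map.

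Call $x$ \emph{regular at time $k$} if $\lambda_1(\Lambda(y_k(x),Q_k))\ge\ve_k$. If $x$ is not regular, then
\begin{equation}\label{irreg}
y_k(x)\text{ has a }\big(Q_k,B(0,\ve_kD(Q_k))\big)\text{-approximation},
\end{equation}
and for this body the bound in Lemma~\ref{local}(i) is $\ll\ve_k^n$.

We will also use an elementary fact. Suppose that the conditional law of each term of a sum, given the past, is bounded by a fixed measure. Then the law of the sum is bounded by the convolution of these measures.

\subsection{Proof of part (b) in the case $d=2$}

\emph{Parameters.} Put $Q_k=100^k$. A rational point has \emph{level} $k$ if its least denominator lies in $[Q_{k-1},Q_k)$. Let $e_k=Q_k^{n+1}(\psi(Q_{k-1})/Q_{k-1})^n$. Since $q\psi(q)^n\gg e_k$ for $Q_{k-2}\le q<Q_{k-1}$, we have $\sum\kappa_2(e_k)<\infty$. With $A$ from Lemma~\ref{local}, define
$$
\ve_k=\sup_i100^{-|i-k|/(50A^2)}e_i.
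$$
By \eqref{kappa}, $\sum\kappa_2(\ve_k)<\infty$. Moreover $100\le r_k/r_{k+1}\le100^2$, and $\psi(q)/q\le r_k$ for $q\ge Q_{k-1}$. Put
$$
L_k=\log_{100}(1/\ve_k),\qquad K_k=\ve_k^{-1/(12n)},\qquad h_k=\lceil2AL_k\rceil,\qquad H_k=2Ah_k.
$$
For large $k$ we have $H_k\le k$ and
\begin{equation}\label{slow}
|L_i-L_k|\le L_k/10\qquad\text{if }|i-k|\le H_k.
\end{equation}
Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. With $|\cdot|_2$ the Euclidean norm on $\R^2$, let
$$\chi_k(z)=\zeta\big(\log(|z|_2/r_k)/\log K_k\big).$$
For large $k$ this function equals $1$ on $B(0,4r_k)$ and vanishes outside $B(0,K_kr_k)$. It satisfies
\begin{equation}\label{cap}
\sup|\nabla^i\chi_k|=o(r_k^{-i})\quad(i=1,2),\qquad\int|\nabla\chi_k|^2\ll1/L_k.
\end{equation}

\smallskip
\emph{Construction.} We need four definitions.
\begin{itemize}
\item A point $x\in[0,1]^2$ is \emph{alive at time $k$} if, for all $k_0\le i\le k$, it is regular at time $i$ and $|\nabla f_i(x)|\le1$.
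\item A rational point $a$ of level $k$ is \emph{isolated} if $|a-b|>K_k^3r_i$ for all rational $b\ne a$ of any level $i\in[k-h_k,k]$.
\item An isolated point $a$ of level $k>k_0$ is \emph{active} if $|y_{k-1}(x_0)-a|\le3r_k$ for some $x_0$ alive at time $k-1$. We call $x_0$ a \emph{witness} for $a$.
\item An active point $a$ of level $k$ \emph{covers} the points of $B(a',K_kr_k)$.
\end{itemize}
Choose $t_k$ uniformly in $[-1,1]^m$ and a fair sign $\sigma_k$, independently of each other and of the past. With $\mathbf e=(1,0,\dots,0)\in\R^m$, define on $\R^2$
$$
g_k(x)=r_kt_k+20\,\sigma_kr_k\sum_{a\text{ active of level }k}\chi_k(x-a')\,\mathbf e.
$$

We check by induction that
\begin{equation}\label{gk}
|g_k|\le21r_k,\qquad|\nabla g_k|\le1,\qquad|\nabla^2g_k|\le1/r_k.
\end{equation}
Assume this at the earlier steps, and let $x_0$ be a witness for $a$. Then
$$|\nabla f_{k-1}(z)|\le1+\sum_{i<k}\min\{2,|z-x_0|/r_i\}.$$
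This is at most $2$ on $B(x_0,4r_k)$, and $\ll\log K_k$ on $B(x_0,2K_kr_k)$. Hence
\begin{equation}\label{near}
|y_{k-1}(z)-a|\le K_k^2r_k\qquad\text{if $a$ covers $z$.}
\end{equation}
Suppose that $z$ is also covered by some $b\ne a$ of level $i\in[k-h_k,k]$. By \eqref{near} and \eqref{slow},
$$|a-b|\le K_k^2r_k+22r_i+K_i^2r_i\le K_k^3r_i,$$
which is impossible because $a$ is isolated. Thus
\begin{equation}\label{sep}
\begin{gathered}\text{if $a$ has level $k$ and covers $z$, then no other}\\ \text{point with level in $[k-h_k,k]$ covers $z$.}\end{gathered}
\end{equation}
In particular the bumps in $g_k$ have disjoint supports, and \eqref{gk} follows from \eqref{cap}.

Next we show that, for $a$ isolated of level $k$ and $x$ alive at time $k-1$,
\begin{equation}\label{dodge}
|y(x)-a|\ge r_k.
\end{equation}
Suppose not. Then $|y_{k-1}(x)-a|\le23r_k$. By \eqref{near} and isolation, no point of level $k$ other than $a$ covers $x$. If $a$ were not active, we would have $g_k(x)=r_kt_k$, and then $x$ would be a witness for $a$. So $a$ is active. A witness $x_0$ satisfies $|x-x_0|\le4r_k$, whence $|f_{k-1}(x)-a''|\le11r_k$. As $\chi_k(x-a')=1$, we get $|f(x)-a''|\ge(20-11-2)r_k$, a contradiction.

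\smallskip
\emph{The distribution of $y_l(x)$.} Let $k_0\le j<l$ and $S\subset\{j+1,\dots,l\}$. Let $\mathcal E_S$ be the event that $x$ is within $r_j$ of a point alive at time $j$, and that $S$ is exactly the set of levels in $(j,l]$ at which $x$ is covered. We claim that, for Borel $E\subset\R^n$,
\begin{equation}\label{avg}
\PP\big(\mathcal E_S,\ y_l(x)\in E\big)\ll21^{m\#S}\sup_B\frac{\mu(E\cap B)}{\mu(B)},
\end{equation}
where $B$ runs over the balls $B(y_0,10r_j)$ with $\lambda_1(\Lambda(y_0,Q_j))\ge\ve_j$.

Whether a given $x$ is covered at level $i$ is determined by $\cF_{i-1}$. If it is not covered, then $g_i(x)$ is conditionally uniform on $B(0,r_i)$. If it is, the conditional law is at most $21^m$ times the uniform law on $B(0,21r_i)$. So, given $x$ and $\cF_j$, the law of $f_l(x)$ restricted to $\mathcal E_S$ has density $\ll21^{m\#S}r_j^{-m}$ and is supported on $B(f_j(x),r_j)$.

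Now tile $[0,1]^2$ by squares $T$ with sides between $r_j/2$ and $r_j$. If $T$ comes within $r_j$ of a point $x_0$ alive at time $j$, then \eqref{gk} shows that $y_l(T)\subset B(y_j(x_0),10r_j)$. Integrating over each such $T$ and summing gives \eqref{avg}.

If $j<k_0\le l$, we drop the first condition in $\mathcal E_S$. Then \eqref{avg} holds with $B=B(0,2)$, because $f_{k_0}$ is uniformly distributed. For such $j$ we use the global case of Lemma~\ref{local} below.

\smallskip
\emph{Three estimates.} First take $l=k$, $j=k-H_k$ and $\delta=100^{-2h_k}$. By \eqref{sep} and \eqref{slow}, only sets with $\#S\le4A+1$ occur, and there are $\ll L_k^{4A+1}$ of them. Since $\delta\le\ve_j$ and $Q_k/Q_j=\delta^{-A}$, Lemma~\ref{local} applies to the balls in \eqref{avg}. By \eqref{irreg}, for $k\ge k_0$,
\begin{equation}\label{est1}
\PP(x\text{ alive at time }k-1,\text{ not regular at time }k)\ll L_k^{4A+1}\ve_k^n\ll\kappa_2(\ve_k).
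\end{equation}

Suppose next that $|y(x)-a|<r_k$ for a non-isolated $a$ of level $k$. Then there is $b\ne a$ of some level $i\in[k-h_k,k]$ with
$$|y_k(x)-a|\le2r_k,\qquad|y_k(x)-b|\le2K_k^3r_i.$$
Here $2K_k^3r_i\le D(Q_i)\le D(Q_k)/\delta$. So Lemma~\ref{local}(ii), with $Q'=Q_i$, and \eqref{slow} give
\begin{equation}\label{est2}
\PP(x\text{ alive at time }k-1,\text{ such an $a$ exists})\ll L_k^{4A+2}\,\ve_k\,K_k^{3n}\,\ve_k^{9/10}\ll\kappa_2(\ve_k).
\end{equation}

Finally take $l=k-1$, $j=k-h_k$ and $\delta=\ve_k^2$, so that again $\delta\le\ve_j$ and $Q_k/Q_j\ge\delta^{-A}$. For each active $a$ of level $k$ choose a witness $x_0$. The sets $B(x_0,r_k)\cap[0,1]^2$ have area at least $r_k^2$, and they are disjoint by \eqref{sep}. Their points satisfy $|y_{k-1}(x)-a|\le5r_k$ and, by \eqref{sep}, the event $\mathcal E_\emptyset$. By \eqref{avg} and Lemma~\ref{local}(i), the expected number of active points of level $k$ is therefore $\ll\ve_k/r_k^2$. With \eqref{cap} this gives
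\begin{equation}\label{est3}
\EE\int|\nabla g_k|^2\ll\ve_k/L_k\ll\kappa_2(\ve_k).
\end{equation}

\smallskip
\emph{Conclusion.} Because of the signs $\sigma_k$, the sequence $\nabla f_k(x)$ is a martingale starting at $0$. By \eqref{est3} and Doob's inequality,
$$\EE\sup_k|\nabla f_k(x)|^2\ll\sum_{k>k_0}\kappa_2(\ve_k).$$
Thus $f\in W^{1,2}$ almost surely. Together with \eqref{est1} and \eqref{est2}, this also shows that for large $k_0$, with probability at least $1/2$, the point $x$ is always alive and none of the events in \eqref{est2} occurs. By \eqref{dodge}, we then have $|y(x)-a|\ge r_k$ for all rational $a$ of every level $k>k_0$.

On the other hand, $\psi(q)/q$ is decreasing. So an irrational point of $W(\psi)$ is at distance less than $\psi(q)/q$ from infinitely many rational points with least denominator $q$. Hence $y(x)\notin W(\psi)$ for almost all such $x$, and \eqref{goal} holds.\qed

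\subsection{Proof of part (c)}
For curves the bumps must be much wider, and we adapt their width to the spacing of the rational points near the graph.

\smallskip
\emph{Parameters.} Fix $1/2<\beta<\min\{\alpha,1\}$, and $0<\lambda<1/4$ with $\lambda(n+1)<\alpha-\beta$. Put
$$Q_k=(k!)^\lambda,\qquad\ve_k=k^{-\beta},\qquad h=\lceil6A/\lambda\rceil.$$
For large $k$ we have $100\le r_k/r_{k+1}\le k$ and $Q_k/Q_{k-h}\ge k^{5A}$. Also
\begin{equation}\label{slack}
\psi(q)/q=o(r_k)\qquad(Q_{k-1}\le q<Q_k),
\end{equation}
since $Q_k^{n+1}(\psi(q)/q)^n\ll k^{\lambda(n+1)-\alpha}$ in this range. Now $x$ is called \emph{alive at time $k$} if it is regular at all times from $k_0$ to $k$.

\smallskip
\emph{Construction.} We build nested partitions $\cP_k$ of $[0,1)$ into half-open dyadic intervals, such that $f_k$ is continuous and is affine on each member of $\cP_k$. Let $\cP_{k_0}=\{[0,1)\}$.

At step $k$, call $J\in\cP_{k-1}$ \emph{live} if it is within $r_k$ of a point alive at time $k-1$. An \emph{obstacle} is a rational point $a$ with denominator at most $Q_k$, such that $a'$ lies in a live interval and $|a''-f_{k-1}(a')|\le25r_k$. A dyadic interval $I\subset J\in\cP_{k-1}$ is \emph{crowded} if two distinct obstacles lie over $3I\cap J$. Here $3I$ is the concentric interval of three times the length.

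Bisect each $J\in\cP_{k-1}$. Then keep bisecting any interval $I$ for which $|I|>kr_k$, or which is crowded and has $|I|\ge2r_k$. The result is $\cP_k$. Its members have lengths in $[r_k,kr_k]$, and the crowded ones have length less than $2r_k$.

Call $I\in\cP_k$ \emph{occupied} if it is not crowded and an obstacle lies over it. Two adjacent intervals in the same $J$ cannot both be occupied, because the shorter lies in the triple of the longer. Every $J$ was bisected, so a maximal run of consecutive occupied intervals has at most two members, and at most two obstacles lie over it. For each run we can therefore choose $s\in\{0,10,20\}$ such that these obstacles satisfy
$$|a''-f_{k-1}(a')-sr_k\mathbf e|\ge5r_k.$$
Assign this $s$ to all endpoints of intervals in the run, and assign $s=0$ to all other endpoints. At each endpoint let $g_k=r_k(s\mathbf e+t)$, where the vectors $t$ are independent and uniform in $[-1,1]^m$. Interpolate linearly. Then $|g_k|\le21r_k$, and $|g_k'|\le22r_k/|I|$ on $I\in\cP_k$. In particular $|f_k'|\le22k$.

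Let $a$ be rational with denominator at most $Q_k$. Suppose that $a'$ lies in a live member of $\cP_{k-1}$ and in an uncrowded member of $\cP_k$. Whether or not $a$ is an obstacle, $|f_k(a')-a''|\ge4r_k$. Hence
\begin{equation}\label{dodge1}
|f(a')-a''|\ge r_k.
\end{equation}

\smallskip
\emph{The distribution of position and slope.} Let $l\in\{k-1,k\}$ and $j=k-h$. Let $E_\xi\subset\R^n$ $(\xi\in\R^m)$ be a jointly Borel family of sets. We claim that
\begin{equation}\label{avg1}
\PP\big(x\text{ in a live member of }\cP_{k-1},\ y_l(x)\in E_{f_l'(x)}\big)\ll(\log k)^h\sup_{\xi,B}\frac{\mu(E_\xi\cap B)}{\mu(B)}.
\end{equation}
Here $|\xi|\le22k$, and $B$ runs over the balls allowed in Lemma~\ref{local} with $\delta=k^{-5}$ and $P\in\{1,Q_j\}$.

Condition on $x$ and $\cF_{i-1}$. These determine the length $\ell$ of the member of $\cP_i$ that contains $x$. The pair $(g_i(x),g_i'(x))$ is then uniformly distributed on a subset of $B(0,21r_i)\times B(0,22r_i/\ell)$ of volume $(2r_i)^{2m}\ell^{-m}$. There are $\ll\log i$ possible values of $\ell$. So the conditional law is $\ll(\log i)\,\pi_i\otimes\nu_i$, where $\pi_i$ is uniform on $B(0,21r_i)$ and $\nu_i$ is a probability measure on $B(0,22)$. Neither measure depends on $x$ or on the past.

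Suppose that $j\ge k_0$. It follows that, given $x$ and $\cF_j$, the law of
$$\big(f_l(x)-f_j(x),\ f_l'(x)-f_j'(x)\big)$$
is $\ll(\log k)^h\,\pi\otimes\nu$. Here $\pi$ is uniform on $B(0,22r_{j+1})$, and $\nu$ is a fixed probability measure on $B(0,22h)$.

Divide $[0,1)$ into dyadic intervals $T$ of length between $r_{j+1}/(2k)$ and $r_{j+1}/k$. On each $T$ the slope $f_j'$ is constant. The set
$$\{(x,z):x\in T,\ |z-f_j(x)|\le22r_{j+1}\}$$
can be covered by cubes of side $|T|$ and total volume $\ll|T|r_{j+1}^m$. We need only consider those $T$ that come within $2kr_j$ of a point $x_0$ alive at time $j$, since the others meet no live interval. For such $T$ the cubes lie within $O(k^2r_j)$ of $y_j(x_0)$ and have radius $\gg r_j/k^2$. They are therefore allowed in Lemma~\ref{local} with $P=Q_j$. Integrating over $T$ for each value of the slope, and then summing over $T$, gives \eqref{avg1}.

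If $j<k_0$, we start instead from the uniformly distributed constant $f_{k_0}$. The same argument gives \eqref{avg1} with $B=B(0,2)$.

\smallskip
\emph{Energy.} Put
$$\mathcal D_k=\sum_{I\in\cP_k}\frac{r_k^2}{|I|}.$$
The members of $\cP_k$ that are halves of members of $\cP_{k-1}$ contribute at most $4(r_k/r_{k-1})^2\mathcal D_{k-1}\le\mathcal D_{k-1}/2$. Those of length greater than $kr_k/2$ contribute at most $4/k^2$. Any other $I$ has a crowded parent, which lies in a live interval on which $f_{k-1}$ is affine. So, if $x\in I$ and $\ell=|I|$, there are two obstacles in $y_{k-1}(x)+\Omega(\ell,f_{k-1}'(x))$, where
$$
\Omega(\ell,\xi):=\{(u,v)\in\R\times\R^m:\ |u|\le4\ell,\ |v-u\xi|\le25r_k\}.
$$
For $|\xi|\le22k$ this body contains a ball about $0$ of radius $\gg r_k/k$ and lies in one of radius $\ll k^2r_k$. Also $Q_k^{n+1}\mu(\Omega(\ell,\xi))\asymp\ve_k\ell/r_k$. By \eqref{avg1} and Lemma~\ref{local}(ii), the expected total length of these intervals of length $\ell$ is $\ll(\log k)^h(\ve_k\ell/r_k)^2$. We multiply by $(r_k/\ell)^2$ and sum over the $O(\log k)$ values of $\ell$, obtaining
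$$
\EE\mathcal D_k\le\tfrac12\EE\mathcal D_{k-1}+O\big(k^{-2\beta}(\log k)^{h+1}\big).
$$
Since $\beta>1/2$, it follows that $\sum_k\mathcal D_k<\infty$ almost surely.

We have $\int|g_k'|^2\ll\mathcal D_k$. For $i<k$ the slope $g_i'$ is constant on each member of $\cP_i$, and so
$$\Big|\int g_i'\cdot g_k'\Big|\ll\sum_{I\in\cP_i}\frac{r_i}{|I|}\,r_k=\frac{r_k}{r_i}\mathcal D_i.$$
Therefore $\sup_k\int|f_k'|^2\ll\sum_k\mathcal D_k$, and $f\in W^{1,2}$ almost surely.

\smallskip
\emph{Conclusion.} By \eqref{irreg}, \eqref{avg1} and Lemma~\ref{local}(i), the probability that $x$ first fails to be regular at time $k$ is $\ll(\log k)^hk^{-n\beta}$. For $k=k_0$ this follows directly from the global case. As $n\beta>1$, for large $k_0$ the point $x$ is always alive with probability at least $1/2$.

The points within $r_k$ of a crowded member of $\cP_k$ form a set of measure $\ll\mathcal D_k$. So almost surely $x$ lies in only finitely many of these sets, $x\in(0,1)$, and $f$ is differentiable at $x$. Suppose that such an $x$ is always alive and that $y(x)\in W(\psi)$. By \eqref{slack}, for infinitely many $k$ there is a rational $a$ with denominator at most $Q_k$ and $|y(x)-a|=o(r_k)$. Differentiability at $x$ gives $|f(a')-a''|=o(r_k)$, which contradicts \eqref{dodge1}. This proves \eqref{goal}.\qed

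\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2} using Theorem~\ref{main}}
Let $c>0$ and $\psi(q)=c\,(q\,\ell_{d,t}(q))^{-1/n}$ for large $q$. If $t=0$, then \eqref{series} diverges. Part (a), applied along a sequence $c\to0$, shows that the lower limit in Theorem~\ref{thm2} vanishes almost everywhere. If $t>0$, part (b) or (c) gives a $C^1$ manifold on which it is at least $c^n$ on a set of positive measure. This proves Theorem~\ref{thm2}.

For $d\ge3$, Theorem~\ref{thm1} is a case of part (a). For $d\le2$ take $\psi(q)=(q\log q\log\log q)^{-1/n}$ for large $q$. Then $\sum\psi(q)^n$ diverges, while part (b) applies if $d=2$ and part (c) applies if $d=1$.\qed

\end{document}
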